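\documentclass[12pt,letterpaper]{amsart}
\usepackage{geometry,amssymb,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Om}{\Omega}
\newcommand{\Omc}{\overline{\Omega}}
\newcommand{\ep}{\varepsilon}
\newcommand{\dbar}{\overline{\partial}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\dv}{div}

\title[Absolutely continuous spectrum on convex domains]{Absolutely
continuous spectrum of the $\dbar$-Neumann Laplacian on smooth bounded
convex domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

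\begin{document}
\begin{abstract}
Let $\Om$ be a smooth bounded convex domain in $\C^n$. If two parallel
complex tangent hyperplanes meet $b\Om$ in sets with different Dirichlet
spectra, then the $\dbar$-Neumann Laplacian on $(0,n-1)$-forms has
absolutely continuous spectrum. Otherwise its spectrum is countable. In
particular, the eigenforms on a smooth bounded pseudoconvex domain need
not be complete.
\end{abstract}
\maketitle

Let $\Om$ be a bounded pseudoconvex domain in $\C^n$, $n\geq2$, and let
$1\leq q\leq n$. The $\dbar$-Neumann Laplacian
$\Box_q=\dbar\dbar^*+\dbar^*\dbar$ is a self-adjoint operator on
$L^2_{(0,q)}(\Om)$ with a bounded inverse $N_q$. We take the forms
$d\bar z_J$ to be orthonormal, so that $\Box_q$ acts on coefficients as
$-\Delta/4$. For $q=n$ the boundary condition is the Dirichlet condition.
For $q<n$ it is not elliptic, and $\Box_q$ may have essential spectrum.
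This happens exactly when $N_q$ is not compact. On convex domains Fu and
Straube \cite{FS} decided when this is the case.

\begin{theorem*}[Fu--Straube]
On a bounded convex domain $\Om$, the operator $N_q$ is compact if and
only if $b\Om$ contains no $q$-dimensional complex variety or,
equivalently, no affine one.
\end{theorem*}

We refer to \cite{Straube} for the theory of compactness, and to
\cite{WYZ,Yuan} for recent counterexamples outside the convex class.
Much less is known about the nature of the spectrum once compactness
fails. The basic example is due to Fu \cite{Fu}.

\begin{theorem*}[Fu]
On a polydisc the spectrum of $\Box_q$, $1\leq q\leq n-1$, consists of
eigenvalues, and the smallest one has infinite multiplicity.
\end{theorem*}

Chakrabarti \cite{Ch10} computed the spectrum of a product in terms of
its factors. In \cite[Section 5]{Ch13} he raised the problem of the
nature of the essential spectrum on domains of Hartogs triangle type,
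asking whether they behave like the polydisc. The corresponding question
for smooth domains is the following: \emph{does the $\dbar$-Neumann
Laplacian on a smooth bounded pseudoconvex domain always have pure point
spectrum?} (We remember a version of it from the problem list of the 2014
AIM workshop on the Cauchy--Riemann equations, but could not check the
wording there.) The closest results that we know of concern the essential
spectrum as a set. \v{C}u\v{c}kovi\'c and \c{S}ahuto\u{g}lu \cite{CS}
bounded the essential norm of $N_q$ from below on convex and worm
domains. With Huo \cite{CHS} they found intervals in the essential
spectra of Hermitian squares of Hankel operators on the polydisc. Such
information cannot distinguish continuous spectrum from dense point
spectrum.

In this paper we answer the question in the negative in every dimension
$n\geq2$, and we find all smooth convex domains on which $\Box_{n-1}$ has
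pure point spectrum. Throughout, smooth means $C^\infty$.

A \emph{face} of a smooth bounded convex domain $\Om$ is a set
$F=\Omc\cap H$, where $H$ is a complex affine hyperplane tangent to
$b\Om$. The faces are compact and convex, and they partition $b\Om$. Two
faces are \emph{parallel} if their hyperplanes are. Let
$\lambda_1(F)\leq\lambda_2(F)\leq\cdots$ be the Dirichlet eigenvalues of
$-\Delta/4$ on the interior of $F$ in $H$. If this interior is empty we
put $\lambda_k(F)=\infty$ for all $k$. Let $m_F(E)$ be the number of $k$
with $\lambda_k(F)<E$.

\begin{theorem}\label{ThmAC}
Let $F_0$ and $F_1$ be parallel faces of a smooth bounded convex domain in
$\C^n$. Then at almost every $E>0$ the absolutely continuous part of
$\Box_{n-1}$ has multiplicity at least $|m_{F_0}(E)-m_{F_1}(E)|$. In
particular, $\sigma_{ac}(\Box_{n-1})$ contains the interval
$(\lambda_k(F_0),\lambda_k(F_1))$ for every $k$.
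\end{theorem}

This is the only obstruction to completeness of the eigenforms.

\begin{theorem}\label{ThmPP}
The following are equivalent for a smooth bounded convex domain $\Om$ in
$\C^n$.
\begin{itemize}
\item[i.] $L^2_{(0,n-1)}(\Om)$ has an orthonormal basis of eigenforms of
$\Box_{n-1}$.
\item[ii.] $\Box_{n-1}$ has no absolutely continuous spectrum.
\item[iii.] The spectrum of $\Box_{n-1}$ is countable.
\item[iv.] $\lambda_k(F_0)=\lambda_k(F_1)$ for all $k$ and all parallel
faces $F_0,F_1$.
\end{itemize}
\end{theorem}

Under a mild hypothesis we obtain the absolutely continuous spectrum
exactly.

\begin{corollary}\label{Cor1}
Let $\Om$ be a smooth bounded convex domain in $\C^n$ on which $N_{n-1}$
is not compact. Assume that every face is parallel to a face with empty
interior, as is the case when $b\Om$ has no Levi flat open subset. Then
\[\sigma_{ac}(\Box_{n-1})=\sigma_{ess}(\Box_{n-1})=[\lambda_*,\infty),
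\qquad \lambda_*=\inf_F\lambda_1(F)<\infty.\]
\end{corollary}

\begin{corollary}\label{Cor2}
Let $\Om$ be a smooth bounded convex domain in $\C^2$ whose strongly
pseudoconvex points are dense in $b\Om$. Then the eigenforms of $\Box_1$
are complete if and only if $b\Om$ contains no analytic disc.
\end{corollary}

\begin{remark}
Let $\phi\geq0$ be a smooth convex function on $\R$ that vanishes exactly
on $(-\infty,1]$, and let
\[\Om=\{(z,t+is)\in\C^{n-1}\times\C:\phi(|z|^2+t^2)+s^2<1\}.\]
The faces with interior are the balls $\{|z|^2\leq1-t^2\}\times\{t\pm i\}$,
$|t|<1$. They are parallel to the face $\{(0,1+i)\}$. Hence
$\sigma_{ac}(\Box_{n-1})=[j^2/4,\infty)$, where $j$ is the first positive
zero of the Bessel function $J_{n-2}$. On a circular convex domain, in
contrast, parallel faces are rotations of each other, so the spectrum is
countable. Our results do not decide whether singular continuous spectrum
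can occur.
\end{remark}

The paper has three sections. In the first we localize the spectrum at a
face and compare $N_{n-1}$ there with an operator on a product domain. In
the second we prove Theorem \ref{ThmAC}. We cut $\Om$ along a hypersurface
through $F_0$ and $F_1$, show that the cut commutes modulo trace class with
a unitary function of $\Box_{n-1}$, and compute an index. This scheme is
borrowed from the theory of quantum Hall edge currents \cite{KS,ABJ,BW}.
Theorem \ref{ThmPP} and the corollaries are proved in the last section.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Localization of the spectrum}

From now on $\Om$ is smooth, bounded and convex, $\Box=\Box_{n-1}$ and
$N=N_{n-1}$. We write $Q$ for the form of $\Box$, with domain
$\DD=\Dom\dbar\cap\Dom\dbar^*$ and norm $\|u\|_Q=Q(u,u)^{1/2}$, and $\Pi_I$
for the spectral projections of $\Box$. The sign $\lesssim$ denotes an
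inequality up to a constant factor.

We use the following facts from \cite[Chapter 2]{Straube}. Forms smooth on
$\Omc$ are dense in $\DD$ and in $\Dom\dbar$. The operator $\dbar N$ is
bounded from $L^2$ to the Sobolev space $W^1_0$, and taking the normal
component is bounded from $\DD$ to $W^1_0$. Finally, for $u\in\DD$ and
$b\in C^2(\Omc)$ with $b\leq0$,
\begin{equation}\label{EqBasic}
\sideset{}{'}\sum_J\sum_k\Big\|\frac{\partial u_J}{\partial\bar z_k}\Big\|^2
\leq\|u\|_Q^2,\qquad
\sideset{}{'}\sum_K\sum_{j,k}\int_\Om e^b\,b_{z_j\bar z_k}u_{jK}
\overline{u_{kK}}\leq\|u\|_Q^2.
\end{equation}

Let $F$ be a face. Unitary affine coordinates
$(z,w)\in\C^{n-1}\times\C$, $w=t+is$, are \emph{adapted} to $F$ if
$F\subset\{w=0\}$ and $\Om\subset\{s>0\}$. We regard $F$ and its interior
$D$ as subsets of $\C^{n-1}$. The sets $\Om_\ep=\Om\cap\{|w|<\ep\}$ shrink
to $F$ as $\ep\to0$. A bounded sequence in $L^2(\Om)$ \emph{concentrates
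at $F$} if its norm outside each $\Om_\ep$ tends to $0$.

Near $F$ the domain is defined by $\rho=h(z,t)-s$, where $h\geq0$ is
smooth and convex on a convex neighborhood of $F$. We call $(z,t,y)$, with
$y=-\rho$, the \emph{chart}. For $k<n$ let
\[B_k=-\rho_{z_k}/\rho_w,\qquad L_k=\partial_{z_k}+B_k\partial_w,\qquad
W=t+ih-B\cdot z,\]
and let $\ell\geq0$ be the sum of the values of the Levi form of $\rho$ on
the $L_k$. The functions $B,W,\ell$ depend only on $(z,t)$, and
$w'=W+B\cdot z'$ is the equation of the complex tangent hyperplane at the
boundary point over $(z,t)$. In the chart
$L_k=\partial_{z_k}+\frac12B_k\partial_t$, and $\partial_{\bar w}$ is a
nonvanishing multiple of $M=\partial_y-\gamma\partial_t$, where
$\gamma=1/(h_t-i)$. Since $h$ and $\nabla h$ vanish on $F$,
\begin{equation}\label{EqFlat}
h+|B|+|\nabla_zB|\lesssim t^2\quad\text{and}\quad
|\partial_tB|\lesssim|t|\qquad\text{for }z\in D.
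\end{equation}
For any vector $X$ we have $\rho_wXB_k=-\operatorname{Hess}\rho(X,L_k)$.
The real Hessian is nonnegative, so the Cauchy--Schwarz inequality applies
to it. Also $XW=-z\cdot XB$ when $X$ is complex tangential. Hence
\begin{equation}\label{EqDual}
|\nabla B|\lesssim\sqrt\ell,\qquad
|XB|+|XW|\lesssim\ell\quad\text{for }X=L_k,\overline L_k.
\end{equation}

Let $(-1)^{k-1}u_k$ be the coefficient of a $(0,n-1)$-form $u$ that omits
$d\bar z_k$, where $z_n=w$. Then $\dbar u$ has the coefficient
$\sum\partial u_k/\partial\bar z_k$, and $\dbar^*u$ has the coefficients
$\pm(\partial u_k/\partial z_j-\partial u_j/\partial z_k)$, $j<k$. We put
\[a=u_n,\qquad u'=(u_1,\ldots,u_{n-1}),\qquad \nu=u'+Ba.\]
In the chart the boundary condition for $\DD$ is $\nu=0$. The coefficients
of $\dbar u$ and $\dbar^*u$ are linear combinations, with smooth
coefficients, of
\begin{equation}\label{EqList}
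a,\quad L_ka,\quad\overline L_ka,\quad Ma,\quad\nu,\quad\nabla\nu,
\end{equation}
and $Ma$ does not occur in $\dbar^*u$. Finally, let $\LL(s)=\log(C/s)$,
with $C$ so large that $\LL>4$ on $\Om$.

\begin{lemma}\label{LemEst}
In coordinates adapted to $F$ the following hold for $u\in\DD$.
\begin{itemize}
\item[i.] $\|s^{-1}\LL(s)^{-3/4}u'\|\lesssim\|u\|_Q$.
\item[ii.] $\|\one_{\{z\in A\}}a\|\lesssim|A|^{1/(4n-4)}\|u\|_Q$ for
measurable $A\subset\C^{n-1}$.
\item[iii.] If $\{u^j\}$ is bounded in $\DD$ and concentrates at $F$, then
$\liminf(\|u^j\|_Q^2-\lambda\|u^j\|^2)\geq0$ for all
$\lambda<\lambda_1(F)$.
\item[iv.] On a fixed compact part of the chart the $L^2$ norms of the
functions \eqref{EqList} are $\lesssim\|u\|_Q$, and for $0<\delta<1$
\[\|\one_{\{y<\delta\}}\nu\|\lesssim\delta\|u\|_Q,\qquad
\|\one_{\{y<\delta\}}\sqrt\ell\,a\|\lesssim\delta^{1/2}\|u\|_Q.\]
\end{itemize}
\end{lemma}

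\begin{proof}
By density we may work with smooth forms. For i.\ use \eqref{EqBasic} with
$b=-\LL(s+\eta)^{-1/2}$, for which
$16b_{w\bar w}\geq(s+\eta)^{-2}\LL(s+\eta)^{-3/2}$, and let $\eta\to0$.

Next let $\theta_k\in C_0^\infty(\C^{n-1})$ for $k<n$, and put
$\dv\theta=\sum\partial\theta_k/\partial z_k$. The vector field
$\sum\theta_k\bar a(a\partial_{z_k}-u_k\partial_w)$ is tangent to $b\Om$,
so its divergence has integral zero. That divergence is
\[|a|^2\dv\theta+\sum_k\theta_k\bar a\,(a_{z_k}-\partial_wu_k)
+\sum_k\theta_k\big(a\,\overline{a_{\bar z_k}}-u_k\overline{a_{\bar w}}\big).\]
By \eqref{EqBasic} we get
\begin{equation}\label{EqTheta}
\Big|\int_\Om|a|^2\dv\theta\Big|\leq2\big\||\theta|u\big\|\,\|u\|_Q
\leq\big\||\theta|u\big\|^2+\|u\|_Q^2.
\end{equation}
The first inequality shows that the compactly supported real function
$z\mapsto\int|a(z,w)|^2\,dt\,ds$ has total variation $\lesssim\|u\|_Q^2$ on
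$\R^{2n-2}$. The inequalities of Sobolev and H\"older now give ii.

For iii.\ choose a convex neighborhood of $F$ in $\C^{n-1}$ with first
eigenvalue $\lambda'>\lambda$ and positive eigenfunction $\psi$. Take
$\theta_k=-\psi_{\bar z_k}/\psi$ near $F$, so that
$\dv\theta-|\theta|^2=\lambda'$ there. Since $(u^j)'\to0$ by i.,
\eqref{EqTheta} gives $\|u^j\|_Q^2\geq\lambda'\|u^j\|^2-o(1)$.

For iv.\ we may assume that $u$ is supported in the chart. The facts quoted
above bound everything in \eqref{EqList} except $L_ka$. This differs from
the coefficient $a_{z_k}-\partial_wu_k$ of $\dbar^*u$ by
$\partial_w\nu_k-a\,\partial_wB_k$. The estimate for $\nu$ is Poincar\'e's
inequality. Finally, \eqref{EqBasic} with $b=e^{\rho/\delta}-1$ shows that
the Levi form of $\rho$ on $aL_k-\nu_k\partial_w$ has integral
$\lesssim\delta\|u\|_Q^2$ over $\{y<\delta\}$. This gives the last estimate.
\end{proof}

Let $\sigma_F$ be the set of $E>0$ such that $(N-1/E)u^j\to0$ for some
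sequence of unit vectors concentrating at $F$.

\begin{lemma}\label{LemLoc}
We have $\sigma_F\subset[\lambda_1(F),\infty)$ and
$\sigma_{ess}(\Box)\subset\bigcup_F\sigma_F$.
\end{lemma}

\begin{proof}
The first inclusion is Lemma \ref{LemEst}\,iii.\ applied to $Nu^j$. For
real $\chi\in C^\infty(\Omc)$ and $u,v\in\Dom\Box$, expanding
$Q(\chi u,v)-Q(u,\chi v)$ gives
\begin{equation}\label{EqComm}
\begin{split}
\langle[\chi,N]\Box u,\Box v\rangle
={}&\langle[\dbar,\chi]u,\dbar v\rangle
+\langle[\dbar^*,\chi]u,\dbar^*v\rangle\\
&-\langle\dbar u,[\dbar,\chi]v\rangle
-\langle\dbar^*u,[\dbar^*,\chi]v\rangle.
\end{split}
\end{equation}
Let $\chi$ be a cutoff function of $(W,B,y)$ that equals $1$ near the
origin. It equals $1$ near $F$, and its support can be put in any
neighborhood of $F$. By \eqref{EqDual},
$|[\dbar^*,\chi]u|\lesssim\ell|a|+|\nu|$. Lemma \ref{LemEst}\,iv.\ and
Rellich's lemma in the interior show that $[\dbar^*,\chi]:\DD\to L^2$ is
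compact. As $\dbar N$ is compact, so is $[\chi,N]$.

Now let $E\in\sigma_{ess}(\Box)$, and take weakly null unit vectors $u^j$
with $(N-1/E)u^j\to0$. They tend to $0$ in $L^2_{loc}(\Om)$, so a
subsequence of $|u^j|^2dV$ converges to a probability measure on $b\Om$.
Let $F$ meet its support. For each $\chi$ as above,
$\liminf\|\chi u^j\|>0$ and $(N-1/E)\chi u^j\to0$. A diagonal sequence
shows that $E\in\sigma_F$.
\end{proof}

We now assume $D\neq\emptyset$. We say that $F$ is \emph{cylindrical} if
for each $D'\Subset D$ there is $\ep>0$ such that $\Om$ coincides with
$D'\times w(\Om)$ in $D'\times\{|w|<\ep\}$. Let $\HH$ be the upper
half-plane. We define planar domains $G\supset G_K$, $K>0$, in two ways.
\begin{itemize}
\item[(I)] For any $F$: $G=\HH$ and $G_K=\{s>K|w|^2\}$.
\item[(II)] For cylindrical $F$: $G=w(\Om)$, and $G_K$ is the image of
$\HH\cap\{|\zeta|<1/K\}$ under a conformal map $\HH\to G$ that fixes $0$.
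\end{itemize}
Let $P_G$ be the Bergman projection, and let $N_D$ be the inverse of the
Dirichlet operator $-\Delta/4$ on $D$. Let $N_F$ act as $N_D\otimes P_G$ on
the coefficient $a$ and as $0$ on $u'$. All functions and operators are
extended by zero to $\C^n$. The next proof tests forms against products
$\psi(z)g(w)$ with $g$ holomorphic and concentrated, a device used to prove
noncompactness in \cite{FS,CS,CCS}.

\begin{lemma}\label{LemModel}
In both cases
$\|(\varphi(N)-\varphi(N_F))\one_{\{w\in G_K\}}\|\to0$ as $K\to\infty$, for
every continuous $\varphi$ with $\varphi(0)=0$.
\end{lemma}

\begin{proof}
We first claim that for fixed $K$
\begin{equation}\label{EqBerg}
\|(P_G-P_{G_K})\one_{G_{K'}}\|\to0\quad\text{as }K'\to\infty.
\end{equation}
In case (I) use the variable $\zeta=-1/w$, in which $G_K$ is
$\{\operatorname{Im}\zeta>K\}$, and take the Fourier transform in
$\operatorname{Re}\zeta$. At each frequency $\xi>0$ the operator $P_{G_K}$
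is the projection onto the span of
$e^{-\xi\operatorname{Im}\zeta}\one_{\{\operatorname{Im}\zeta>K\}}$, and it
vanishes for $\xi<0$. The square of the norm in \eqref{EqBerg} is therefore
\[\sup_{\xi>0}e^{-2(K'-K)\xi}(1-e^{-2K\xi})\leq K/(K'-K).\]
In case (II) the Bergman kernels of $\HH$ and of the half-disc of radius
$R$ differ by $R^2/\pi(R^2-\zeta\overline{\zeta'})^2$. So
$(P_G-P_{G_K})\one_{G_{2K}}$ is Hilbert--Schmidt, and \eqref{EqBerg}
follows.

Call a bounded sequence $\{f_j\}$ \emph{admissible} if its norm outside
each $\{w\in G_K\}$ tends to $0$. By \eqref{EqBerg}, $P_G$ and $N_F$
preserve admissibility. By polynomial approximation it suffices to show
that $(N-N_F)f_j\to0$ for admissible sequences. We estimate $\|Nf\|$ by a
constant times $\sup\{|\langle f,u\rangle|:\|u\|_Q\leq1\}$.

By Lemma \ref{LemEst}\,i.\ we may assume $f_j'=0$, and we identify $f_j$
with its last coefficient. Let $D'\Subset D$. By Lemma \ref{LemEst}\,ii.,
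the part of an admissible sequence with $z\notin D'$ contributes
$O(|F\setminus D'|^{1/(4n-4)})$ in the limit. For large $K$ we have
$D'\times G_K\subset\Om$; in case (I) this follows from \eqref{EqFlat}. The
Cauchy transform and \eqref{EqBasic} give
\[\|(1-P_{G_K})a\|_{L^2(D'\times G_K)}
\lesssim\operatorname{diam}(G_K)\|u\|_Q.\]
Using \eqref{EqBerg}, we let $j\to\infty$, then $K\to\infty$, and then
$D'\to D$. We conclude that $N(f_j-\one_DP_Gf_j)\to0$. So we may assume
$f_j\in L^2(D)\otimes A^2(G)$, where $A^2(G)$ is the Bergman space.

For $\psi\in C_0^\infty(\C^{n-1})$ and $g\in A^2(G)$, a $(0,n-2)$-form with
the single coefficient $\psi(z)g(w)$ and without $d\bar w$ belongs to
$\Dom\dbar$. Pairing such forms with $\dbar^*u$ shows that
$\partial_{z_k}P_Ga$ is, up to sign, $P_G$ applied to a coefficient of
$\dbar^*u$, on all of $\C^{n-1}$. As $P_Ga$ has compact support in $z$,
\begin{equation}\label{EqSlice}
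\|P_Ga\|_{W^1(\C^{n-1};A^2(G))}\lesssim\|u\|_Q.
\end{equation}
The restriction $W^1(\C^{n-1})\to L^2(D)$ is compact. Hence $N$, like
$N_F$, has small norm on the tensor product of $A^2(G)$ with the span of
the high eigenfunctions of $D$. It remains to treat $f_j=\phi g_j$, where
$\phi$ is an eigenfunction of $D$ with eigenvalue $\lambda$ and
$\{g_j\}\subset A^2(G)$ is admissible.

We claim that for $\psi\in C_0^\infty(D)$
\begin{equation}\label{EqQuasi}
N(-\tfrac14\Delta\psi\cdot g_j)-\psi g_j\to0.
\end{equation}
In case (I) admissibility means that the frequencies $\xi$ of $g_j$
concentrate at $0$, and $d/d\zeta$ corresponds to $g\mapsto(w^2g)'$. After
changing $g_j$ by $o(1)$ we therefore have $(w^2g_j)'\to0$. Then $wg_j$ and
$w^2g_j'$ tend to $0$ in $L^2$ on bounded sets. Let $\kappa(w)$ be a cutoff
with small support that equals $1$ near $0$. In case (II) we have $B=0$ on
the support of $\psi\kappa$. Let $v_j$ be the form with $a=\psi\kappa g_j$
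and $\nu=0$. It lies in $\DD$, as one sees by approximating $g_j(w)$ with
$g_j(w+i\eta)$. By \eqref{EqFlat},
\[v_j-\psi g_j\to0,\qquad\dbar v_j\to0,\qquad\dbar^*v_j-\omega_j\to0,\]
where $\omega_j$ is the formal adjoint of $\dbar$ applied to $\psi g_j$.
Since $\omega_j\in\Dom\dbar$ and
$\dbar\omega_j=-\frac14\Delta\psi\cdot g_j$, we get
$Q(v_j,u)=\langle-\frac14\Delta\psi\cdot g_j,u\rangle+o(1)\|u\|_Q$. This
proves \eqref{EqQuasi}.

Finally, let $\|u^j\|_Q\leq1$ and
$\alpha_j(z)=\langle a^j(z,\cdot),g_j\rangle$. These functions are bounded
in $W^1(\C^{n-1})$ by \eqref{EqSlice}, and they tend to $0$ in $L^2$ off
each neighborhood of $F$. As $D$ is convex, their weak limit points
$\alpha$ lie in $W_0^1(D)$. So
$\langle\lambda\phi+\frac14\Delta\psi,\alpha\rangle
=\frac14\langle\nabla(\phi-\psi),\nabla\alpha\rangle$, and therefore
\[\limsup_j\|N((\lambda\phi+\tfrac14\Delta\psi)g_j)\|
\lesssim\|\phi-\psi\|_{W^1}.\]
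Letting $\psi\to\phi$ and using \eqref{EqQuasi}, we get
$\lambda Nf_j-f_j\to0$, as required.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Proof of Theorem \ref{ThmAC}}

The following regularity statement is the source of the trace class
estimate. Its proof uses cutoffs whose complex tangential derivatives are
controlled by the Levi form. This idea is familiar from work on
hypoellipticity \cite{Kohn,BPZ}.

\begin{lemma}\label{LemReg}
Let $F$ be a face and let $E>0$ be different from all $\lambda_k(F)$. There
are a bounded open interval $I\ni E$, a number $\ep_1>0$, and a continuous
linear map $S:\Ran\Pi_I\to C^\infty_{(0,n-1)}(\Omc)\cap\DD$ such that
$Su=u$ on $\Om_{\ep_1}\cap\{|t|\leq s\}$. If $E<\lambda_1(F)$, one can have
$Su=u$ on all of $\Om_{\ep_1}$.
\end{lemma}

\begin{proof}
It suffices to define $S$ on the $N$-invariant space
$\KK=\Ran\Pi_I\cap\ker\dbar$. Indeed, its orthogonal complement in
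$\Ran\Pi_I$ is spanned by finitely many smooth forms, namely $\dbar^*$ of
eigenforms of $\Box_n$.

\emph{Step 1: a lower bound.} Let $\mu=1/E$. There are $C_0$ and $\ep$ such
that
\begin{equation}\label{EqGap}
\|v\|\leq C_0\|(N-\mu)v\|+C_0\|\one_{\mathcal B}v\|
\quad\text{for $v$ supported in }\Om_\ep.
\end{equation}
If $E<\lambda_1(F)$, this holds with $\mathcal B=\emptyset$ because
$E\notin\sigma_F$. If $E>\lambda_1(F)$, choose $0\leq\varphi\leq1$ equal to
$1$ near $\mu$ and to $0$ near the spectrum of $N_F$ in case (I). Lemma
\ref{LemModel} gives $K$ with $\|\varphi(N)\one_{\{w\in G_K\}}\|\leq1/4$.
By Lemma \ref{LemEst}\,i.\ and ii.,
$\|\varphi(N)\one_{\Om_\ep\cap\{z\notin D\}}\|\leq1/4$ for small $\ep$.
Since $\|v-\varphi(N)v\|\lesssim\|(N-\mu)v\|$, we obtain \eqref{EqGap}, for
small $\ep<1/(2K)$, with
\[\mathcal B=\Om_\ep\cap\{z\in D,\ s\leq2Kt^2\}.\]
We fix $I$ so small that $C_0\|(N-\mu)\Pi_I\|\leq1/2$.

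\emph{Step 2: cutoff functions.} Let $\tau$ be a large power of $2$, and put
\[r=\tau^{-5/9},\qquad\delta=r^{5/3},\qquad\eta=r^{1/12}.\]
For $j\geq0$ choose smooth $\theta_j:\R\to[0,1]$ with $\theta_j=1$ on
$(-\infty,1]$, $\theta_j=0$ on $[2,\infty)$, and $\theta_{j+1}=1$ near the
support of $\theta_j$. Below, implied constants may depend on $j$ but not
on $\tau$. With $d=|(W,B)|$ and $T=\gamma\partial_t$, define
\[\chi_j^0=\theta_j\Big(\frac{d^2}{\ep_0^2}\Big)\,
\theta_j\Big(\frac{|W|^2}{C_1(|B|^2+r^2)}\Big),\qquad
\chi_j=\chi_j^0+yT\chi_j^0+\tfrac12y^2T^2\chi_j^0.\]
The second factor of $\chi_j^0$ is omitted if $E<\lambda_1(F)$. We use
these functions only for $y\leq2\delta$. Since $|t|+h\lesssim d$, they are
then supported in $\{|w|<\ep\}$ if $\ep_0$ is small. We claim that the
following hold for suitable $C_1$, $\ep_0$ and $\ep_1$.
\begin{itemize}
\item[(a)] $\chi_0=1$ on the set where we want $Su=u$.
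\item[(b)] $y\lesssim r^2$ on $\mathcal B\cap\operatorname{supp}\chi_j$.
\item[(c)] $|\nabla\chi_j|\lesssim1/r$, $|M\chi_j|\lesssim1$, and
$|X\chi_j|\lesssim r^{-3/4}\sqrt\ell+\delta/r$ for $X=L_k,\overline L_k$.
\end{itemize}
If $E<\lambda_1(F)$ this is clear from \eqref{EqDual}. Otherwise we may
assume that $D$ contains a ball $\{|z|\leq c\}$. By convexity
$h(z,t)\leq h(0,t)+|z||\nabla_zh|\lesssim t^2+|B|$. So near $F$ the
inequality $|t|\leq s=h+y$ implies $|W|\lesssim|B|+r$. This determines
$C_1$ and gives (a). For $z\in D$ we have $|t|\lesssim|W|$ by
\eqref{EqFlat}, hence $|t|\lesssim t^2+r$ on the support of $\chi_j$. For
small $\ep_0$ this forces $|t|\lesssim r$, and (b) follows.

For (c) we first show that $\ell\lesssim d^{1/2}$. We have
$0\leq h(\cdot,t)\lesssim d(z,t)$ on the convex hull of $z$ and the ball.
For $0<\sigma\leq1$ this hull contains a ball of radius $c\sigma$ within
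distance $O(\sigma)$ of $z$. There the cubic Taylor polynomial of
$h(\cdot,t)$ at $z$ is $O(d+\sigma^4)$. Hence
$|\nabla_z^2h|\lesssim\sigma^{-2}(d+\sigma^4)$. Taking $\sigma=d^{1/4}$
gives $\ell\lesssim|\nabla_z^2h|+|B|\lesssim d^{1/2}$.

The derivatives of order $m$ of $\chi_j^0$ with respect to $(W,B)$ are
$O((d+r)^{-m})$. This gives the first bound in (c). It also gives the
second, since $M\chi_j=-\frac12y^2T^3\chi_j^0$ and $\delta^2\leq r^3$. By
\eqref{EqDual} and the chain rule,
\[|X\chi_j^0|\lesssim\frac{\ell}{d+r},\qquad
|XT^m\chi_j^0|\lesssim r^{-m}\Big(\frac{\ell}{d+r}+1\Big)\quad(m=1,2).\]
As $\ell/(d+r)\lesssim r^{-3/4}\sqrt\ell$, the third bound follows.

\emph{Step 3: commutators.} Choose real
$\beta_j\in C_0^\infty(\R^{2n-1}\setminus\{0\})$ with $\beta_{j+1}=1$ near
the support of $\beta_j$ and $\sum_{m\in\mathbb Z}\beta_0(2^{-m}\xi)=1$ for
$\xi\neq0$. Let $\Lambda_j$ be the Fourier multiplier $\beta_j(\xi/\tau)$
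in the variables $(z,t)$. Let $\kappa$ be a fixed cutoff in the chart that
equals $1$ near $\{d\leq2\ep_0,\ y=0\}$. Put
\[A_j=\chi_j\,\theta_j(y/\delta)\Lambda_j\kappa,\qquad
A_j^\dagger=\kappa\Lambda_j\theta_j(y/\delta)\,\overline{\chi_j}.\]
On $(0,n-1)$-forms these operators act on the components $(a,\nu)$, so they
preserve $\DD$, with norms polynomial in $\tau$. On other forms they act on
the coefficients.

A prime on a commutator means that we drop the terms in which $\partial_y$
falls on $\theta_j(y/\delta)$. We claim that for $v\in\DD$
\begin{equation}\label{EqSmall}
\|[\dbar^*,A_j]'v\|+\|[\dbar^*,A_j^\dagger]'v\|\lesssim\eta\|v\|_Q,\qquad
\|[\dbar,A_j]'v\|\lesssim\|v\|+\eta\|v\|_Q.
\end{equation}
The commutator of $\Lambda_j$ with a fixed smooth function has norm
$O(1/\tau)$. By Lemma \ref{LemEst}\,iv.\ it therefore suffices to commute
$A_j$ and $A_j^\dagger$ with the derivatives in \eqref{EqList}. Note that
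Lemma \ref{LemEst}\,iv.\ applies to $\Lambda_j\kappa v$ as well as to $v$,
with the same bounds, because the commutators of $\Lambda_j$ with these
derivatives are uniformly bounded on $L^2$.

Let $X=L_k$ or $\overline L_k$. Up to $O(1/\tau)$, the operator
$[X,\Lambda_j]$ is a sum of bounded multipliers composed with first
derivatives of $B_k$ or $\overline B_k$. These derivatives are
$O(\sqrt\ell)$ by \eqref{EqDual}. With (c) we see that the terms $Xa$
contribute at most a constant times
$(r^{-3/4}\delta^{1/2}+\delta/r)\|v\|_Q\leq2\eta\|v\|_Q$. The terms
$\nabla\nu$ contribute $O(\delta/r)\|v\|_Q$. The term $Ma$, which occurs
only in $\dbar$, contributes $O(\|v\|)$. This proves \eqref{EqSmall}.

Now let $u\in\KK$, $\|u\|\leq1$, and $\omega=\dbar^*u$, so that
$\dbar\omega=\Box u$. Two kinds of errors are $O(\tau^{-\infty})$,
uniformly in $u$. First, all powers of $\Delta$ applied to $f=u$ or
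$f=\omega$ are bounded in $L^2$. By interior estimates, $\nabla^mf$ has
norm $O(\delta^{-m})$ on $\{y\geq\delta\}$. Since $\tau\delta=\tau^{2/27}$,
\begin{equation}\label{EqInt}
\|\Lambda_j(g\kappa f)\|_{W^m(\{y\geq\delta\})}=O(\tau^{-\infty})
\end{equation}
for every $m$ and every fixed smooth $g$. So the dropped terms are
negligible when those of $A_j$ are applied to $u$, or those of
$A_j^\dagger$ are paired with $\omega$. Second, the $A_j$ are tangential
semiclassical operators with parameter $1/\tau$ and symbols in the class
$S_{5/9}$ in $(z,t)$, with no loss in the frequency variable. Rescaling
$(z,t)$ by $r$ turns them into standard semiclassical operators with
parameter $1/(r\tau)$; see \cite[Chapter 4]{Zworski}. The symbol of
$A_{j+1}$ is $1$ near the support of the symbol of $A_j$. So, with
negligible error, we may insert $A_{j+1}$ to the right of $A_j$ and of its
primed commutators, and $A_{j+1}^\dagger$ to the left of
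$[\dbar^*,A_j^\dagger]'$.

\emph{Step 4: iteration.} Let $x_j$ and $q_j$ be the suprema of $\|A_ju\|$
and $\|A_ju\|_Q$ over the unit ball of $\KK$. Then $x_j\lesssim q_j$. Write
\[e_j=\eta(q_j+q_{j+1}+q_{j+2})+O(\tau^{-\infty}).\]
Since $\dbar u=0$, Step 3 gives
\begin{equation}\label{EqTwo}
\|\dbar A_ju\|\lesssim x_{j+1}+e_j,\qquad
\|\dbar^*A_ju-A_j\omega\|\lesssim\eta q_{j+1}+O(\tau^{-\infty}).
\end{equation}
For $v\in\DD$ we have
\[\langle A_j\omega,\dbar^*v\rangle
=\langle\Box u,A_j^\dagger v\rangle
-\langle\omega,[\dbar^*,A_j^\dagger]v\rangle.\]
In the last term we may pass to the primed commutator and replace $\omega$
by $A_{j+1}\omega$, whose norm is controlled by \eqref{EqTwo}. The first
term on the right differs from $\langle A_j\Box u,v\rangle$ only through
the commutator of $A_j$ with the smooth Gram matrix of the components
$(a,\nu)$. Hence
\begin{equation}\label{EqWeak}
|\langle\dbar^*A_ju,\dbar^*v\rangle-\langle A_j\Box u,v\rangle|
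\lesssim e_j\|v\|_Q.
\end{equation}
Taking $v=A_ju$ and using \eqref{EqTwo}, we get
\begin{equation}\label{EqQ}
q_j\lesssim x_j+x_{j+1}+e_j.
\end{equation}

Next take $v=Nf$ with $\|f\|\leq1$. As $\dbar Nf$ is bounded in $W_0^1$ and
$A_ju$ is supported in $\{y\leq2\delta\}$, we have
$|\langle\dbar A_ju,\dbar Nf\rangle|\lesssim\delta q_j$. Thus
\eqref{EqWeak} yields $\|A_ju-NA_j\Box u\|\lesssim e_j$. We apply this to
$Nu$. By the choice of $I$,
\[C_0\|(N-\mu)A_ju\|\leq\tfrac12x_j+O(e_j).\]
Moreover, $\partial_y=M+\gamma\partial_t$ gives
$\|\partial_yA_ju\|\lesssim q_j+\tau x_{j+1}+O(\tau^{-\infty})$. By (b),
and since $r^2\tau=r^{1/5}\leq\eta^2$,
\[\|\one_{\mathcal B}A_ju\|^2\lesssim r^2\|A_ju\|\,\|\partial_yA_ju\|
\lesssim e_j^2.\]
Now \eqref{EqGap} gives $x_j\lesssim e_j$, and \eqref{EqQ} becomes
\[q_j\lesssim\eta(q_j+\cdots+q_{j+3})+O(\tau^{-\infty}).\]
The $q_j$ are $O(\tau^p)$ with $p$ independent of $j$, and $\eta$ is a
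negative power of $\tau$. Iterating, we find that $q_0=O(\tau^{-\infty})$.

\emph{Step 5: the operator $S$.} All $\Delta^mu$ are bounded in $L^2$ and
the boundary is noncharacteristic. So each $\partial_y^m(\kappa u)$ is
bounded in $L^2$ in $y$, with values in a tangential Sobolev space of
negative order \cite[Theorem B.2.9]{Hormander}. Hence every Sobolev norm of
$A_0u$ grows at most polynomially in $\tau$. By interpolation it is
$O(\tau^{-\infty})$. Summing over all sufficiently large powers $\tau$ of
$2$, we define, in the components $(a,\nu)$,
\[Su=\kappa\Big(\kappa u-\sum_\tau\Lambda_0\kappa u\Big)
+\kappa\sum_\tau(1-\theta_0(y/\delta))\Lambda_0\kappa u+\sum_\tau A_0u.\]
The first term is smooth because the expression in parentheses has bounded
tangential frequencies. The second is smooth by \eqref{EqInt}, and the
third by what we just proved. All bounds are uniform on the unit ball of
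$\KK$, and the boundary condition $\nu=0$ is preserved. By (a), $Su=u$ on
the required set.
\end{proof}

\begin{lemma}\label{LemZ}
Let $0<E'<\infty$, and let $Z$ be the union of the faces with
$\lambda_1\leq E'$. Then $Z$ is compact, and the map
$p\mapsto T_p^{\C}(b\Om)$ has zero differential on $Z$. If $F\subset Z$ is
a face, then $s\lesssim t^2$ on $Z$ near $F$, in coordinates adapted to
$F$.
\end{lemma}

\begin{proof}
A face through a point close to $F$ is almost parallel to $F$ and lies in a
small neighborhood of $F$. The first eigenvalues of shrinking neighborhoods
of the convex set $F$ tend to $\lambda_1(F)$. So $\lambda_1$ is lower
semicontinuous, and $Z$ is closed. The Levi form vanishes on $Z$, so the
second assertion follows from \eqref{EqDual}.

By the Faber--Krahn inequality the volumes of the faces in $Z$ have a
positive lower bound. Hence a face $F'\subset Z$ close to $F$ contains a
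point $(z_*,t_*+is_*)$ with $z_*\in D$. By \eqref{EqFlat}, both $s_*$ and
the slope $B$ of $F'$ are $O(t_*^2)$. So $w=t_*+O(t_*^2)$ on $F'$.
\end{proof}

We also need the following result \cite[Theorem 2.1]{ABJ}.

\begin{theorem*}[Asch--Bourget--Joye]
Let $U$ be unitary and let $P$ be an orthogonal projection such that
$[P,U]$ is of trace class. If $PUP$ has index $m\neq0$ on $\Ran P$, then
$U$ is a trace class perturbation of a unitary operator that has the
bilateral shift of multiplicity $|m|$ as a direct summand.
\end{theorem*}

By the Birman--Krein theorem \cite{BK}, unitary operators that differ by a
trace class operator have unitarily equivalent absolutely continuous parts.
So the absolutely continuous part of such a $U$ has multiplicity at least
$|m|$ almost everywhere on the circle.

\begin{proof}[Proof of Theorem \ref{ThmAC}]
Fix $E$ different from all eigenvalues of $F_0$ and $F_1$, put
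$m_j=m_{F_j}(E)$, and assume $m_0>m_1$. It suffices to prove the
multiplicity bound near $E$. Fix $E'>E$, with $E'<\lambda_1(F_1)$ if
$m_1=0$, and let $Z$ be as in Lemma \ref{LemZ}.

\emph{Step 1: the cut.} Let $(z,w_j)$, $w_j=t_j+is_j$, be adapted to $F_j$.
Then $w_1$ is an affine function of $w=w_0$. The convex domain $w(\Om)$ has
interior tangent discs at its boundary points $p_j=w(F_j)$. Join $p_0$ to
$p_1$ by a smooth simple arc in $w(\Om)$ that is $\{t_j=0\}$ near $p_j$.
Let $G^+$ be the side of the arc that is $\{t_0>0\}$ near $p_0$. At both
points $t_j$ increases in the positive direction of the boundary, so $G^+$
is $\{t_1<0\}$ near $p_1$.

Let $\vartheta:\R\to[0,1]$ be smooth, equal to $0$ on $(-\infty,-1/3]$ and
to $1$ on $[1/3,\infty)$. Choose a smooth $Y_0:w(\Om)\to[0,1]$ such that
\[Y_0=\vartheta\Big((-1)^j\,
\frac{\operatorname{arsinh}(t_j/s_j)}{\log(1/s_j)}\Big)
\quad\text{near }p_j,\]
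and $Y_0=\one_{G^+}$ outside a compact set
$\mathcal T\subset w(\Om)\cup\{p_0,p_1\}$. We take $\mathcal T$ to contain
the arc and to coincide with $\{|t_j|\leq s_j^{2/3}\}$ near $p_j$. Note that
\begin{equation}\label{EqSlow}
|\nabla Y_0|\lesssim\frac1{s_j\LL(s_j)}\quad\text{near }p_j.
\end{equation}

Let $k\in C^\infty(\Omc)$ be a real extension of the function
$|\rho_z|^2/|\partial\rho|^2$ on $b\Om$, where $\rho$ is any defining
function. At boundary points where $k=0$, the value of $w$ lies on the
boundary of $w(\Om)$. By Lemma \ref{LemZ}, the set
$(Z\cap\{w\in\mathcal T\})\setminus(F_0\cup F_1)$ is compact, so $k$ has a
positive lower bound $k_0$ on it. By the same lemma and Sard's theorem, the
compact set $k(Z)$ has measure zero. Choose $0<k_1<k_2<k_0$ with
$[k_1,k_2]\cap k(Z)=\emptyset$. Let $\chi:\R\to[0,1]$ be smooth, equal to
$1$ on $(-\infty,k_1]$ and to $0$ on $[k_2,\infty)$. Put
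\[V=\Om\cap\{w\in G^+,\ k<k_1\},\qquad P=\one_V,\qquad Y=Y_0(w)\chi(k).\]
Then $Y$ and $P$ are equal and locally constant outside the compact set
\[\mathcal C=\Omc\cap\big(\{w\in\mathcal T,\ k\leq k_2\}
\cup\{k_1\leq k\leq k_2\}\big),\]
and $\mathcal C\cap Z\subset F_0\cup F_1$. Let $\Gamma\subset\mathcal C$ be
the closure of $\Om\cap bV$. Near $F_j$ it lies in $\{t_j=0\}$.

\emph{Step 2: a trace class commutator.} We apply Lemma \ref{LemReg} at
$F_0$, at $F_1$, and at the other faces that meet $\Gamma$, all of which
have $\lambda_1>E'$. Inside $\Om$ we use elliptic regularity. A finite
partition of unity near $\Gamma$ then gives an interval $I\ni E$ and a
continuous map $S:\Ran\Pi_I\to C^\infty_{(0,n-1)}(\Omc)\cap\DD$ such that
$v=u-Su$ vanishes near each point of $\Gamma\setminus(F_0\cup F_1)$. We
shrink $I$ so that its closure lies in $(0,E')$ and contains no eigenvalue
of $F_0$ or $F_1$.

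Clearly $\dbar Pv=P\dbar v$ and $\dbar P\dbar^*v=P\dbar\dbar^*v$ in $\Om$.
We also have $Pv\in\Dom\dbar^*$ and $\dbar^*Pv=P\dbar^*v$. To see this, let
$\zeta_\ep(w)$ be $0$ where some $|w_j|<\ep$ and $1$ where both
$|w_j|>2\ep$, with $|\nabla\zeta_\ep|\lesssim1/\ep$. The form
$\zeta_\ep Pv$ is a smooth multiple of $v$, so it lies in $\Dom\dbar^*$, and
\[|\dbar^*(\zeta_\ep Pv)-\zeta_\ep P\dbar^*v|\lesssim|\nabla\zeta_\ep||v|.\]
The right side tends to $0$ in $L^1$, because $\nabla\zeta_\ep$ is bounded
in $L^2$ and its support shrinks to $F_0\cup F_1$. It remains to pair with
forms smooth on $\Omc$, which are dense in $\Dom\dbar$.

Suppose that $\dbar u=0$. Then $\langle Pv,f\rangle=Q(Pv,Nf)$ gives
\[Pu-NP\Box u=PSu-NP\dbar\dbar^*Su-(\dbar N)^*P\dbar Su.\]
The right side is a trace class operator applied to $u$, since it factors
through $C^\infty(\Omc)$. The closed forms have finite codimension in
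$\Ran\Pi_I$. Therefore $[P,N]\Pi_I$ is of trace class. By Duhamel's formula
$[P,e^{i\sigma N}]\Pi_I$ has trace norm $O(|\sigma|)$. By Fourier inversion
$[P,\varphi(N)]\Pi_I$ is of trace class for all $\varphi\in C_0^\infty(\R)$.
Taking adjoints, so is $\Pi_I[P,\varphi(N)]$. If
$\varphi(N)=\varphi(N)\Pi_I$, then $(1-\Pi_I)[P,\varphi(N)](1-\Pi_I)=0$,
and $[P,\varphi(N)]$ itself is of trace class.

Let $J\Subset I$ be an open interval containing $E$. Let $g$ be smooth,
equal to $1$ to the left of $J$ and to $0$ to the right of $J$, with $g'<0$
on $J$. Put
\[X=g(\Box),\qquad U=e^{2\pi iX}.\]
The preceding paragraph applies to $U-1$. So $[P,U]$ is of trace class.

\emph{Step 3: compact operators.} Let $\Pi=\Pi_{(0,E']}$, and write
$\equiv$ for equality modulo compact operators. By Lemma \ref{LemReg} and
finite coverings in space and in the spectral parameter,
\begin{equation}\label{EqFar}
\psi\Pi,\ \psi\dbar\Pi,\ \psi\dbar^*\Pi\equiv0
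\quad\text{if $\psi$ is bounded and }
Z\cap\operatorname{supp}\psi=\emptyset.
\end{equation}
Fix a small $\ep_2$, and let
$\mathcal T_j=\{|t_j|\leq s_j^{2/3},\ |w_j|\leq\ep_2\}\subset\C^n$. For real
continuous $\varphi$ vanishing on $[0,1/E']$, we have on $L^2(\C^n)$
\begin{equation}\label{EqNear}
\one_{\mathcal T_j}\varphi(N)\equiv\one_{\mathcal T_j}\varphi(N_{F_j}),
\end{equation}
with $N_{F_j}$ as in case (I). If $m_j=0$, the right side is to be read as
$0$, and this is \eqref{EqFar}. Otherwise, given $K$, the part of
$\mathcal T_j$ with $0<|w_j|<\ep$ lies in $\{w_j\in G_K\}$ for small $\ep$.
There the difference has small norm by Lemma \ref{LemModel}. On the
remaining part both sides are compact. For the left side this is
\eqref{EqFar}. For the right side, $w_j$ stays in a compact subset of $\HH$
and $\varphi(N_D)$ has finite rank. This proves \eqref{EqNear}.

Since $I$ contains no eigenvalue of $F_0$ or $F_1$, \eqref{EqFar} and
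\eqref{EqNear} show that $\one_{\mathcal C}(U-1)$ and
$\one_{\mathcal C}X(1-X)$ are compact. Hence
\begin{equation}\label{EqSquare}
(Y-P)(U-1)\equiv0,\qquad Y(1-Y)X(1-X)\equiv0.
\end{equation}

Next we show that $[Y,X]\equiv0$. Consider \eqref{EqComm} with $\chi=Y$.
Near $F_j$ the function $Y$ depends only on $w$, so
$|[\dbar^*,Y]u|\lesssim|\nabla Y||u'|$ there. We use \eqref{EqSlow}, Lemma
\ref{LemEst}\,i., and Hardy's inequality for $\dbar u,\dbar v\in W_0^1$.
They show that the four integrands in \eqref{EqComm} have $L^1$ norm
$\lesssim\LL(\ep)^{-1/4}\|\Box u\|\|\Box v\|$ on $\{|w_j|<\ep\}$. The same
pointwise bounds hold for the smooth approximations
$Y_0((1-\sigma)w+\sigma w_*)$ of $Y_0$, where $w_*\in w(\Om)$ and
$\sigma\to0^+$. So \eqref{EqComm} is valid for $Y$ by dominated convergence.
Outside the sets $\{|w_j|<\ep\}$ the support of $\nabla Y$ misses $Z$, and
\eqref{EqFar} applies. Thus $[Y,N]\Pi$ is a norm limit of compact
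operators. By polynomial approximation $[Y,X]\Pi$ is compact. Since
$X=X\Pi$, it follows as in Step 2 that $[Y,X]$ is compact.

\emph{Step 4: the index.} The images $x,y$ of $X,Y$ in the Calkin algebra
commute. By \eqref{EqSquare} their joint spectrum lies in the boundary of
the unit square, where
\[\big(1+y(e^{2\pi ix}-1)\big)\big(1+(e^{2\pi iy}-1)x\big)=e^{2\pi ixy}.\]
The right side has index $0$. Using \eqref{EqSquare} again, we get
\[\ind(PUP|_{\Ran P})=\ind(1+P(U-1))=-\ind R,\qquad
R=1+(e^{2\pi iY}-1)X.\]
We extend $R$ by the identity to $L^2(\C^n)$. Let
$\psi_j=(e^{2\pi iY_0}-1)\one_{\mathcal T_j}$, which is a function of $w$.
By \eqref{EqFar} and \eqref{EqNear},
\[R\equiv1+R_0+R_1,\qquad R_j=\pi_j\otimes\psi_jP_{\HH}.\]
Here $\pi_j$ is a projection of rank $m_j$ and $P_{\HH}$ acts in the
variable $w_j$. The functions $\psi_0$ and $\psi_1$ have disjoint compact
supports, so $\psi_0P_{\HH}\psi_1$ is Hilbert--Schmidt. Thus
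$R\equiv(1+R_0)(1+R_1)$. The index of $1+R_j$ is $m_j$ times the index of
the Toeplitz operator on $A^2(\HH)$ with symbol $1+\psi_j$.

We transfer this symbol to the unit disc. As $t_j$ increases through $0$,
the function $Y_0$ changes by $(-1)^j$. So near the unit circle the symbol
has the form $(\zeta/|\zeta|)^{(-1)^j}e^{i\phi}$, with $\phi$ real, smooth
and bounded on the disc. By \eqref{EqSlow}, $(1-|\zeta|)|\nabla\phi|\to0$
as $|\zeta|\to1$. Bounded symbols with this property have compact Hankel
operators \cite{Zhu}. Hence replacing $\phi$ by $\sigma\phi$,
$0\leq\sigma\leq1$, gives a norm continuous path of Fredholm Toeplitz
operators, and the index is $-(-1)^j$. We conclude that $\ind R=m_1-m_0$.

Thus $PUP$ has index $m_0-m_1$, and the absolutely continuous part of $U$
has multiplicity at least $m_0-m_1$ almost everywhere. Now $U$ is the
identity on the orthogonal complement of $\Ran\Pi_J$, and $e^{2\pi ig}$
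maps $J$ diffeomorphically onto the circle minus the point $1$. So the same
multiplicity bound holds for $\Box$ almost everywhere on $J$.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section*{Proof of Theorem \ref{ThmPP} and Corollaries}

For a face $F$ with adapted coordinates, the faces parallel to $F$ are the
sets $F^p=\Omc\cap\{w=p\}$, where $p$ runs over the boundary of $w(\Om)$.
We regard them as subsets of $\C^{n-1}$.

\begin{lemma}\label{LemCyl}
If $\lambda_1(F^p)=\lambda_1(F)<\infty$ for all $p$, then $F$ is
cylindrical and $\sigma_F\subset\{\lambda_k(F):k\geq1\}$.
\end{lemma}

\begin{proof}
Any Hausdorff limit of the sets $F^p$ as $p\to0$ is a compact convex subset
of $F$. Its first eigenvalue is at most $\lambda_1(F)$, by the
semicontinuity argument in Lemma \ref{LemZ}. By strict domain monotonicity
the limit is $F$. As the $F^p$ are convex, each $D'\Subset D$ is contained
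in $F^p$ for small $p$. So for $z\in D'$ and small $t$, the graph of
$h(z,\cdot)$ is the boundary of $w(\Om)$. Hence $F$ is cylindrical.

If $\{u^j\}$ concentrates at $F$, then $(N-N_F)u^j\to0$ by case (II) of
Lemma \ref{LemModel}. So for $E\in\sigma_F$ the number $1/E$ lies in the
spectrum of $N_F$, which consists of $0$ and the numbers $1/\lambda_k(F)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmPP}]
By the spectral theorem iii.\ implies i.\ and i.\ implies ii. By Theorem
\ref{ThmAC}, ii.\ implies iv. Assume iv. By Lemmas \ref{LemLoc} and
\ref{LemCyl}, every point of $\sigma_{ess}(\Box)$ is an eigenvalue
$\lambda_k(F)$ of a cylindrical face. These eigenvalues depend only on the
class of faces parallel to $F$. The union of such a class has nonempty
interior in $b\Om$, and different classes are disjoint. So there are at
most countably many of them. Hence $\sigma_{ess}(\Box)$ is countable, and
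so is $\sigma(\Box)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor1}]
By the theorem of Fu and Straube some face has nonempty interior, so
$\lambda_*<\infty$. Theorem \ref{ThmAC} gives
$(\lambda_1(F),\infty)\subset\sigma_{ac}(\Box)$ for every such face. As
$\sigma_{ac}(\Box)$ is closed, Lemma \ref{LemLoc} yields
\[[\lambda_*,\infty)\subset\sigma_{ac}(\Box)\subset\sigma_{ess}(\Box)
\subset[\lambda_*,\infty).\]

It remains to check the assertion about Levi flat subsets. Suppose that all
the faces $F^p$ parallel to some face have nonempty interior. The boundary
of $w(\Om)$ is then covered by the closed sets $\{p:O\subset F^p\}$, where
$O$ runs over the balls with rational center and radius. By Baire's theorem
one of these sets contains an open arc. The product of $O$ with this arc is
a Levi flat open subset of $b\Om$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor2}]
If $b\Om$ contains no analytic disc, then $N_1$ is compact by the theorem
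of Fu and Straube, and the eigenforms are complete. If it contains one,
then $N_1$ is not compact. Since $b\Om$ has no Levi flat open subset,
Corollary \ref{Cor1} shows that $\Box_1$ has absolutely continuous
spectrum.
\end{proof}

\end{document}
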